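\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\sM}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathsf{Id}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Ind}{\mathsf{Ind}}
\newcommand{\FP}{\mathsf{FPdim}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\coev}{\mathsf{coev}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Drin}{\operatorname{Drin}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\lmod}[1]{#1\text{-}\mathsf{mod}}
\newcommand{\mto}{\rightsquigarrow}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
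\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\makeatletter\let\c@equation\c@theorem\makeatother

\title[Reconstructing non-semisimple modular categories]{Reconstructing non-semisimple modular categories from braid group representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{braid group representation, Drinfeld double, local module, modular tensor category, Morita equivalence}

\begin{document}

\begin{abstract}
We prove that a modular category, semisimple or not and in any characteristic, is determined by the representations of the braid groups on the tensor powers of one generating object. More generally, two braided finite tensor categories give the same braid group representations exactly when they have a common braided quotient, and a one-sided comparison of representations detects categories of local modules. As a consequence, the braid group representations attached to the Drinfeld double classify finite-dimensional Hopf algebras up to categorical Morita equivalence. For this, a single number of strands suffices, depending only on the dimension.
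\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to give a complete invariant of modular tensor categories that does not rely on semisimplicity. Throughout, $\Bbbk$ is an algebraically closed field of arbitrary characteristic.

\smallskip

Following Kerler--Lyubashenko \cite{KL} and Shimizu \cite{Shi2}, a \emph{modular category} is a finite ribbon category that is \emph{non-degenerate}, meaning that its M\"uger center is trivial. The terminology is reviewed in Section~\ref{sec:prelim}. Our invariant is the following.

\begin{definition}[Definition~\ref{def:reps}]
Let $X$ be an object of a braided finite tensor category $\cC$, and let $P$ be a projective generator of $\cC$. The \emph{braid group representations of $X$} are the modules
$$\sM_n(X):=\Hom_\cC(P,X^{\otimes n}),\qquad n\geq 1,$$
over the braid groups $B_n$.
\end{definition}

If $\cC=\lmod{H}$ for a quasi-triangular Hopf algebra $H$ and $P=H$, then $\sM_n(X)$ is the vector space $X^{\otimes n}$, on which $B_n$ acts through the R-matrix. We regard each $\sM_n(X)$ as an abstract $B_n$-module. The fusion rules, the associativity constraint, and all maps relating different values of $n$ are forgotten.

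\smallskip

There are now many sources of non-semisimple modular categories. They include relative monoidal centers and braided Drinfeld doubles \cite{LW1}, categories of local modules \cite{LW2,SY1}, and quotients of tilting modules \cite{OU}. So one would like to know when two such categories are equivalent. Even in the semisimple case the $S$- and $T$-matrices do not decide this, by Mignard--Schauenburg \cite{MS}, and this prompted a search for finer invariants \cite{BDGRTW}. Braid group representations are the main tool in the reconstruction theorems of Kazhdan--Wenzl \cite{KW} and Tuba--Wenzl \cite{TW}. Those theorems concern semisimple categories with prescribed fusion rules of classical type, and they rest on the structure of the Hecke and BMW algebras. Our main result assumes neither semisimplicity nor anything about fusion rules.

\begin{theorem}[Corollary~\ref{cor:nondeg}]\label{thm:intro1}
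Let $\cC$ and $\cD$ be non-degenerate braided finite tensor categories with tensor generators $X$ and $Y$. Then the following are equivalent.
\begin{enumerate}
\item There is an equivalence of braided tensor categories $\cC\simeq\cD$ that sends $X$ to $Y$.
\item For suitable projective generators, $\sM_n(X)\cong \sM_n(Y)$ as $B_n$-modules for all $n$.
\end{enumerate}
If they fail, then there is $\lambda<1$ such that, for large $n$, every $B_n$-linear map $\sM_n(X)\to\sM_n(Y)$ has rank at most $\lambda^n\max\{\dim \sM_n(X),\dim\sM_n(Y)\}$.
\end{theorem}

If the twist is recorded as well, then one obtains an equivalence of modular categories [Corollary~\ref{cor:marked}]. Thus, for non-degenerate finite categories, a comparison of monodromy in the style of Drinfeld--Kohno always implies an equivalence of braided categories.

\smallskip

Theorem~\ref{thm:intro1} is a special case of the next result, which says exactly what the braid groups remember about an arbitrary braided finite tensor category.

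\begin{theorem}[Theorem~\ref{thm:main}]
Let $\cC$ and $\cD$ be braided finite tensor categories with tensor generators $X$ and $Y$. Then condition \textnormal{(2)} above holds if and only if there are surjective braided tensor functors $F\colon\cC\to\cE$ and $G\colon\cD\to\cE$ with $F(X)\cong G(Y)$.
\end{theorem}

Next we compare the representations in one direction only. This detects the passage from a braided category $\cD$ to the category $\cD_A^{\loc}$ of local modules over a commutative algebra $A$.

\begin{theorem}[Theorem~\ref{thm:local}]
Let $\cC$ be non-degenerate with tensor generator $X$, and let $\cD$ be any braided finite tensor category. Then $\cC$ is equivalent to a braided tensor subcategory of $\cD_A^{\loc}$, for some simple commutative algebra $A$ in $\cD$, if and only if there is $Y\in\cD$ such that, for suitable projective generators, $\sM_n(X)$ is a quotient of $\sM_n(Y)$ for all $n$.
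\end{theorem}

Finally, we turn to Hopf algebras. Shimizu \cite{Shi1} introduced the $B_n$-modules $\Drin(H)^{\otimes n}$ as invariants of the tensor category $\lmod{H}$. We determine what they classify.

\begin{corollary}[Corollary~\ref{cor:Morita}]
For each $N$ there is an integer $n$, independent of $\Bbbk$, with the following property. If $H$ and $H'$ are Hopf algebras of dimension $N$, then $\lmod{H}$ and $\lmod{H'}$ are Morita equivalent if and only if $\Drin(H)^{\otimes n}\cong\Drin(H')^{\otimes n}$ as $B_n$-modules.
\end{corollary}

Let us outline the method. We encode all intertwiners $\sM_n(X)\to\sM_n(Y)$ in one commutative algebra in the ind-completion of $\cC\boxtimes\ov{\cD}$, where $\ov{\cD}$ has the reversed braiding. This algebra carries a universal matrix $u$ from $X$ to $Y$, and it is an analogue of Majid's braided matrices \cite{Maj}. Intertwiners of large rank force each $u^{\otimes n}$ to be injective on constant vectors. The core of the paper, Theorem~\ref{thm:null}, deduces from this that $X$ embeds in $Y$ over some simple commutative algebra of finite length.

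The strategy of comparing objects over a commutative algebra and then passing to a simple quotient is due to Deligne in the symmetric setting \cite{Del}. The link between commutative algebras in $\cC\boxtimes\ov{\cD}$ and braided equivalences is known for fusion categories \cite{DNO}. Our proof also adapts Martindale's ring of quotients and the Artin--Tate argument from ring theory. It relies on the theorem of Coulembier--Stroi\'nski--Zorman on exact algebras \cite{CSZ}.

\section{Preliminaries on braided finite tensor categories}\label{sec:prelim}

Here we fix conventions and collect the results that we use. We treat tensor functors [Section~\ref{sec:ftc}], braidings [Section~\ref{sec:br}], and commutative algebras [Section~\ref{sec:alg}]. Our general reference is \cite{EGNO}, and we suppress associativity constraints.

\subsection{Finite tensor categories and tensor functors}\label{sec:ftc}

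Let $\cC$ be a finite tensor category. The duals of an object $V$ come with morphisms $\ev\colon V^*\otimes V\to\one$, $\coev\colon\one\to V\otimes V^*$ and $\coev'\colon\one\to{}^*V\otimes V$. A \emph{tensor subcategory} is a full subcategory containing $\one$ and closed under direct sums, subquotients, tensor products and duals. A \emph{tensor generator} is a nonzero object lying in no proper tensor subcategory. Every projective generator is an example.

The Frobenius--Perron dimension is additive on exact sequences, multiplicative on tensor products, at least $1$ on nonzero objects, and invariant under duals and tensor functors \cite[Section~4.5]{EGNO}. So for each projective generator $P$ there is $\kappa>0$ with
\begin{equation}\label{eq:FP}
\kappa^{-1}\,\FP(V)\;\leq\;\dim\Hom_\cC(P,V)\;\leq\;\kappa\,\FP(V)\qquad\text{for all } V\in\cC.
\end{equation}

Tensor functors are exact and faithful. The \emph{image} of a tensor functor $F\colon\cC\to\cE$ between finite tensor categories consists of the subquotients of the objects $F(V)$, and $F$ is \emph{surjective} if its image is $\cE$. The right adjoint $F^R$ satisfies the projection formulas
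$$F^R(\one)\otimes V\cong F^RF(V)\cong V\otimes F^R(\one).$$
Suppose that $F$ is surjective. Since projective objects are injective, every object of $\cE$ is a quotient of some $F(V)$. Also, $F$ preserves projective objects \cite[Theorem~6.1.16]{EGNO}. Hence $F^R$ is faithful and exact. Moreover, $\FP(\cC)=\FP(\cE)\,\FP(F^R(\one))$ by \cite[Lemma~6.2.4]{EGNO}.

\subsection{Braidings and non-degeneracy}\label{sec:br}

For a braided category $\cB$ with braiding $c$, we write $\ov{\cB}$ for $\cB$ with the braiding $c_{W,V}^{-1}\colon V\otimes W\to W\otimes V$. We call $\cB$ \emph{non-degenerate} if the only objects $V$ with $c_{W,V}c_{V,W}=\id$ for all $W$ are the direct sums of copies of $\one$. A tensor functor $\Phi\colon\cB\to\cE$ is \emph{central} if it comes with a lift to a braided functor from $\cB$ to the monoidal center of $\cE$. This provides isomorphisms
$$e_{V,M}\colon\Phi(V)\otimes M\to M\otimes\Phi(V),\qquad\text{with}\quad e_{V,\Phi(W)}=\Phi(c_{V,W}),$$
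natural in $V\in\cB$ and $M\in\cE$. The next lemma is well known.

\begin{lemma}\label{lem:ff}
Let $F\colon\cC\to\cE$ be a surjective tensor functor of finite tensor categories. Then $F$ is an equivalence if \textnormal{(1)} $F^R(\one)\cong\one$, or if \textnormal{(2)} $F$ is braided and $\cC$ is non-degenerate.
\end{lemma}

\begin{proof}
(1) By the projection formula, the unit $V\to F^RF(V)$ is invertible, so $F$ is fully faithful. Each object of $\cE$ is the cokernel of a morphism $F(V)\to F(W)$, so $F$ is essentially surjective.

(2) Put $T=F^R(\one)$, with counit $\varepsilon\colon F(T)\to\one$. The isomorphism $T\otimes V\to F^RF(V)$ is adjoint to $\varepsilon\otimes\id$. Naturality of the braiding of $\cE$ gives $(\varepsilon\otimes\id)F(c_{V,T}c_{T,V})=\varepsilon\otimes\id$. Hence $c_{V,T}c_{T,V}=\id$ for all $V$, and $T$ is a sum of copies of $\one$. As $\Hom(\one,T)=\Bbbk$, part (1) applies.
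\end{proof}

\subsection{Commutative algebras and their modules}\label{sec:alg}

Let $\cB$ be a braided finite tensor category. Its ind-completion $\Ind(\cB)$ is braided, and its tensor product is exact and commutes with colimits. We call an ind-object \emph{finite} if it lies in $\cB$. Every ind-object is the union of its finite subobjects.

An algebra $(R,m)$ in $\Ind(\cB)$ is \emph{commutative} if $m\,c_{R,R}=m$. In that case its one-sided ideals are two-sided. A nonzero algebra is \emph{simple} if it has no nonzero proper ideal, and \emph{prime} if products of nonzero ideals are nonzero.

The right modules over a commutative algebra $R$ form a monoidal category under $\otimes_R$. The free module functor $V\mapsto V\otimes R$ is central, with $e_{V,M}$ induced by $c_{V,M}$. A module $M$ is \emph{local} if its action is unchanged by precomposition with $c_{R,M}c_{M,R}$. Submodules and quotients of local modules are local, and $c$ induces a braiding on local modules \cite{Par}. Replacing $\cB$ by $\ov{\cB}$ gives the same monoidal category of local modules, with the reversed braiding. For a finite algebra $A$, we write $\cB_A$ and $\cB_A^{\loc}$ for the categories of finite modules and finite local modules.

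\begin{theorem}\label{thm:cited}\leavevmode
\begin{enumerate}
\item \textnormal{\cite[Theorem~7.1]{CSZ}} For an algebra in a finite tensor category, the following are equivalent: it is exact; it has no nonzero nilpotent ideal; it is a finite product of simple algebras. In particular, a finite prime algebra is simple.
\item \textnormal{\cite{SY1}, see also \cite[Lemma~2.3]{SY2}} If $A$ is a simple commutative algebra in $\cB$, then $\cB_A$ is a finite tensor category and $\cB_A^{\loc}$ is a braided finite tensor category. \qed
\end{enumerate}
\end{theorem}

\section{Matrices over commutative algebras}\label{sec:matrices}

This section contains the technical core of the paper. We introduce matrices and state the result [Section~\ref{sec:mat}]. We then prove it by passing to a prime quotient [Section~\ref{sec:prime}], to its generic point [Section~\ref{sec:generic}], and to a specialization [Section~\ref{sec:special}]. Throughout, $\cB$ is a braided finite tensor category, and algebras lie in $\Ind(\cB)$.

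\subsection{Matrices and their coefficients}\label{sec:mat}

\begin{definition}
Let $R$ be an algebra and $V,W\in\cB$. A \emph{matrix} $f\colon V\mto W$ over $R$ is a morphism $f\colon V\to W\otimes R$. It corresponds to a map of free right modules $f_R\colon V\otimes R\to W\otimes R$, and matrices are composed accordingly.
\begin{enumerate}
\item We write $\ker f\subseteq V$ for the kernel of $f$, and call $f$ \emph{nonsingular} if $f_R$ is a monomorphism.
\item The \emph{coefficient morphism} of $f$ is $f^\flat=(\ev\otimes\id)(\id\otimes f)\colon W^*\otimes V\to R$. We write $I(f)$ for the ideal generated by its image.
\end{enumerate}
\end{definition}

A nonsingular matrix has zero kernel. The converse fails, as a row of independent variables over a polynomial ring shows. Morphisms of $\cB$ are regarded as matrices through the unit of $R$.

Now let $R$ be commutative. The tensor product of the matrices $f\colon V\mto W$ and $g\colon V'\mto W'$, taken in the monoidal category of $R$-modules, is the composite
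\begin{equation}\label{eq:tensor}
V\otimes V'\longrightarrow W\otimes R\otimes W'\otimes R\xrightarrow{\;\id\otimes c_{W',R}^{-1}\otimes\id\;}W\otimes W'\otimes R\otimes R\xrightarrow{\;\id\otimes m\;}W\otimes W'\otimes R.
\end{equation}
We denote it by $f\otimes g$.

\begin{lemma}\label{lem:mat}
Let $f$ and $g$ be as above, and let $U\in\cB$.
\begin{enumerate}
\item We have $(\id_U\otimes f)_R=\id_U\otimes f_R$ and $c_{U,W}\circ(\id_U\otimes f)=(f\otimes\id_U)\circ c_{U,V}$.
\item If $f$ and $g$ are nonsingular, then so is $f\otimes g$.
\item We have $(f\otimes g)^\flat=m\,(f^\flat\otimes g^\flat)\,(c_{W'^*,\,W^*\otimes V}\otimes\id_{V'})$. Hence $I(f\otimes g)=I(f)I(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (3) follow from \eqref{eq:tensor} and naturality of the braiding. For (3) one uses $(\ev\otimes\id_R)(\id\otimes c_{W',R}^{-1})=(\id_R\otimes\ev)(c_{W'^*,R}\otimes\id)$. Part (2) follows from (1), since $f\otimes g=(f\otimes\id)\circ(\id\otimes g)$ and the tensor product of $\Ind(\cB)$ is exact.
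\end{proof}

The goal of this section is the following form of the Nullstellensatz.

\begin{theorem}\label{thm:null}
Let $u\colon X\mto Y$ be a matrix over a nonzero commutative algebra $R$, with $X\neq0$. Suppose that $\ker(u^{\otimes n})=0$ for all $n\geq1$. Then there are a simple commutative algebra $A$ in $\cB$ and a nonsingular matrix $\bar u\colon X\mto Y$ over $A$. Moreover, $\bar u$ satisfies every relation $u\circ x=y\circ u$, with $x\in\End(X)$ and $y\in\End(Y)$, that holds for $u$.
\end{theorem}

\subsection{Passing to a prime quotient}\label{sec:prime}

\begin{proposition}\label{prop:prime}
Under the hypotheses of Theorem~\ref{thm:null}, there is a prime quotient of $R$ over which $u$ is nonsingular.
\end{proposition}

\begin{proof}
Consider the ideals $I(u^{\otimes n}\circ\iota)$, where $n\geq0$ and $\iota$ is the inclusion of a nonzero subobject of $X^{\otimes n}$. They are nonzero by hypothesis, and each is generated by a finite subobject. This family is closed under products by Lemma~\ref{lem:mat}(3), since tensor products of nonzero objects are nonzero. By Zorn's lemma there is an ideal $\mathfrak p$ that is maximal among those containing no member of the family. Any two strictly larger ideals each contain a member, and so does their product. Thus $R/\mathfrak p$ is prime, and $\ker(u^{\otimes n})=0$ over $R/\mathfrak p$ for all $n$. We may therefore assume that $R$ is prime. By Lemma~\ref{lem:mat}(3), tensor products of nonzero matrices are now nonzero.

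Suppose that $u$ is not nonsingular. Then there is a nonzero matrix $\nu\colon L\mto X$ with $u\circ\nu=0$. Choose a finite subobject $R_0\subseteq R$ such that $\nu$ takes values in $X\otimes R_0$. Put $d=\FP(X)$, and define the finite objects
$$N_n:=(u^{\otimes n})_R\,(X^{\otimes n}\otimes R_0)\;\subseteq\;Y^{\otimes n}\otimes R.$$
Since $u^{\otimes(n+1)}=(u\otimes\id)\circ(\id_X\otimes u^{\otimes n})$, we have $N_{n+1}=(u\otimes\id)_R(X\otimes N_n)$.

Let $T_n$ be the image of the morphism $\nu\otimes u^{\otimes n}\colon L\otimes X^{\otimes n}\to X\otimes Y^{\otimes n}\otimes R$. We have $\nu\otimes u^{\otimes n}=(\id_X\otimes u^{\otimes n})\circ(\nu\otimes\id)$, and $\nu\otimes\id$ takes values in $X\otimes X^{\otimes n}\otimes R_0$. So $T_n\subseteq X\otimes N_n$. Also $(u\otimes\id)_R$ vanishes on $T_n$, because $u\circ\nu=0$. Therefore
\begin{equation}\label{eq:loss}
\FP(N_{n+1})\;\leq\;d\cdot\FP(N_n)-\FP(T_n).
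\end{equation}

To bound $T_n$ from below, consider the nonzero matrix $\nu'=(\id\otimes\nu)\circ\coev'\colon\one\mto{}^*L\otimes X$. The morphism $\nu'\otimes u^{\otimes n}$ has source $X^{\otimes n}$ and takes values in ${}^*L\otimes T_n$. It is a monomorphism: its restriction along the inclusion $\iota$ of a nonzero subobject is $\nu'\otimes(u^{\otimes n}\circ\iota)$, which is nonzero. Hence $d^n\leq\FP(L)\,\FP(T_n)$. Together with \eqref{eq:loss}, this gives
$$\frac{\FP(N_{n+1})}{d^{n+1}}\;\leq\;\frac{\FP(N_n)}{d^n}-\frac{1}{d\cdot\FP(L)}\qquad\text{for all }n\geq0.$$
This is impossible for a sequence of non-negative numbers.
\end{proof}

\subsection{The generic point of a prime algebra}\label{sec:generic}

The next result replaces the field of fractions.

\begin{proposition}\label{prop:generic}
Every prime commutative algebra $R$ embeds in a commutative algebra $\widetilde R$ with the following properties.
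\begin{enumerate}
\item Nonsingular matrices over $R$ are nonsingular over $\widetilde R$.
\item The algebra $\KK:=\Hom(\one,\widetilde R)$ is a field.
\item We have $\dim_\KK\Hom(\one,V\otimes\widetilde R)\leq\FP(V)^2$ for all $V\in\cB$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Call a right $R$-module \emph{torsion} if each of its finite subobjects is killed by a nonzero ideal. Torsion modules are closed under subquotients and under the functors $V\otimes-$, for $V\in\cB$. They are also closed under extensions. Indeed, let $M'$ and $M/M'$ be torsion, and let $M_0\subseteq M$ be finite. Then $M_0J\subseteq M'$ for some nonzero finite $J\subseteq R$. The finite object $M_0J$ is killed by a nonzero ideal $J'$, and $JJ'\neq0$ as $R$ is prime.

Let $\cQ$ be the Serre quotient of the category of right $R$-modules by the torsion modules. It is a left $\cB$-module category, and the action is exact in both variables. Since $R$ is prime, it has no nonzero torsion submodule. Its proper quotients are torsion. So $R$ is a simple object of $\cQ$.

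The functor $V\mapsto\Hom_\cQ(V\otimes R,R)$ on $\cB$ is left exact, so it is represented by an ind-object $\widetilde R$. Composition in $\cQ$ makes $\widetilde R$ an algebra, containing $R$ as a subalgebra. By rigidity, the matrices $V\mto W$ over $\widetilde R$ are the morphisms $V\otimes R\to W\otimes R$ in $\cQ$, compatibly with composition. In particular, a monomorphism $V\otimes R\to W\otimes R$ in $\cQ$ is a nonsingular matrix over $\widetilde R$. This proves (1). Also, $\KK=\End_\cQ(R)$ is a division algebra.

\smallskip

\emph{Commutativity.} For morphisms $a\colon V\to\widetilde R$ and $b\colon W\to\widetilde R$ with $V,W\in\cB$, write $ab=m(a\otimes b)$. We need two observations.
\begin{enumerate}
\item[(i)] For every $b$ there is a nonzero $j\colon J\to R$, with $J\in\cB$, such that $bj$ takes values in $R$. Indeed, $b$ is represented by a module map $M\to R$, where $M\subseteq W\otimes R$ has torsion quotient. Then $W\otimes J\subseteq M$ for some nonzero finite $J\subseteq R$.
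\item[(ii)] If $j\colon J\to R$ is nonzero and $bj=0$, then $b=0$. Indeed, $j_R\colon J\otimes R\to R$ is an epimorphism in $\cQ$, and hence so is $\id_W\otimes j_R$.
\end{enumerate}
Say that $a$ and $b$ \emph{commute} if $ab=(ba)\,c_{V,W}$ and $ab=(ba)\,c_{W,V}^{-1}$. This relation is symmetric in $a$ and $b$. Suppose that $a$ commutes with all morphisms into $R$. Given $b$, choose $j$ as in (i). Then
$$(ab)j=a(bj)=\big((bj)a\big)\,c_{V,W\otimes J}=\big(b(aj)\big)\,(c_{V,W}\otimes\id_J)=\big((ba)\,c_{V,W}\big)j.$$
So $ab=(ba)\,c_{V,W}$ by (ii). The same computation works with the reversed braiding. Hence $a$ commutes with every $b$. We apply this first to morphisms $a$ into $R$. By symmetry, every morphism into $\widetilde R$ then commutes with all morphisms into $R$, and we apply it a second time. So $\widetilde R$ is commutative, and (2) follows.

\smallskip

\emph{The bound.} Let $w_1,\dots,w_r\colon\one\mto V$ be linearly independent over $\KK$. Since $R$ is simple in $\cQ$ with endomorphism field $\KK$, they define a monomorphism $R^{\oplus r}\to V\otimes R$ in $\cQ$. This is a nonsingular matrix $\one^{\oplus r}\mto V$ over $\widetilde R$. Its $n$-th tensor power is nonsingular by Lemma~\ref{lem:mat}(2). So the $r^n$ matrices $w_{i_1}\otimes\cdots\otimes w_{i_n}$ are linearly independent.

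By Lemma~\ref{lem:mat}(1), we have $c_{V,V}\circ(w_i\otimes w_j)=w_j\otimes w_i$. Take $n=rt$. Then each of the $n!/(t!)^r$ rearrangements of $w_1^{\otimes t}\otimes\cdots\otimes w_r^{\otimes t}$ is obtained from it by applying a braid. These braids must be linearly independent over $\Bbbk$ in $\End_\cB(V^{\otimes n})$. The dimension of this algebra is at most the square of the length of $V^{\otimes n}$. Therefore
$$\frac{r^n}{(n+1)^r}\;\leq\;\frac{n!}{(t!)^r}\;\leq\;\FP(V)^{2n}.$$
Taking $n$-th roots and letting $t\to\infty$ gives (3).
\end{proof}

\subsection{Specialization}\label{sec:special}

\begin{proof}[Proof of Theorem~\ref{thm:null}]
By Proposition~\ref{prop:prime}, we may assume that $R$ is prime and $u$ is nonsingular. Take $\widetilde R$ and $\KK$ from Proposition~\ref{prop:generic}. The field $\KK$ acts on $\widetilde R$ by multiplication, and the product of $\widetilde R$ is $\KK$-bilinear. Let $P$ be a projective generator of $\cB$. The functor $\omega=\Hom(P,-)$ on $\Ind(\cB)$ is exact and faithful, and it commutes with colimits. The space $\omega(\widetilde R)\cong\Hom(\one,{}^*P\otimes\widetilde R)$ is finite-dimensional over $\KK$.

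Choose a finite subobject $W\subseteq\widetilde R$ that contains $\one$ and the image of $u^\flat$, and such that $\omega(W)$ spans $\omega(\widetilde R)$ over $\KK$. As $W\cdot W$ is finite, there is a finitely generated $\Bbbk$-subalgebra $O\subseteq\KK$ with $W\cdot W\subseteq O\cdot W$. Then $A_0:=O\cdot W$ is a subalgebra of $\widetilde R$, and $u$ is a nonsingular matrix over $A_0$. So we have an $O$-linear exact sequence
\begin{equation}\label{eq:ses}
0\longrightarrow X\otimes A_0\longrightarrow Y\otimes A_0\longrightarrow C\longrightarrow0.
\end{equation}
The $O$-modules $\omega(A_0)$ and $\omega(C)$ are finitely generated, because $A_0$ and $C$ are quotients of $O\otimes_\Bbbk W$ and $O\otimes_\Bbbk(Y\otimes W)$. After inverting one nonzero element of the domain $O$, we may assume that both modules are free.

Let $\mathfrak m$ be a maximal ideal of $O$, so that $O/\mathfrak m=\Bbbk$. Then $A_1:=A_0/\mathfrak mA_0$ is a nonzero finite commutative algebra. Since $\omega(C)$ is free, \eqref{eq:ses} stays exact modulo $\mathfrak m$. Thus $u$ is nonsingular over $A_1$, and so are its tensor powers. By Proposition~\ref{prop:prime} again, $A_1$ has a prime quotient $A$ over which $u$ is nonsingular. This algebra is finite, so it is simple by Theorem~\ref{thm:cited}(1).

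At each step we either applied an algebra homomorphism to the coefficients of $u$ or passed to a subalgebra containing them. Both operations preserve the relations $u\circ x=y\circ u$.
\end{proof}

\section{Reconstruction from braid group representations}\label{sec:recon}

We now prove the main results. After setting up the representations [Section~\ref{sec:reps}], we apply Theorem~\ref{thm:null} to the algebra of intertwiners [Section~\ref{sec:inter}]. We then deduce the reconstruction theorem [Section~\ref{sec:main}] and its one-sided version [Section~\ref{sec:local}].

\begin{notation}
In this section $\cC$ and $\cD$ are braided finite tensor categories, with projective generators $P$ and $Q$. We put $\cB:=\cC\boxtimes\ov{\cD}$, and $c$ denotes its braiding. We identify $\cC$ and $\ov{\cD}$ with the tensor subcategories $\cC\boxtimes\one$ and $\one\boxtimes\ov{\cD}$. For $V\in\cC$ and $W\in\cD$, both $c_{V,W}$ and $c_{W,V}$ are the identity of $V\boxtimes W$. Braid groups always act on tensor powers of objects of $\cD$ through the braiding of $\cD$.
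\end{notation}

\subsection{Marked objects and their representations}\label{sec:reps}

It costs nothing to keep track of some endomorphisms along with the braiding. Fix a set $\Sigma$. The basic case is $\Sigma=\varnothing$.

\begin{definition}\label{def:reps}
A \emph{marked object} of $\cC$ is a nonzero object $X$ with endomorphisms $x_s$, for $s\in\Sigma$. Morphisms of marked objects are required to intertwine these endomorphisms. We regard
$$\sM_n(X):=\Hom_\cC(P,X^{\otimes n})$$
as a module for $B_n$ and the operators $x_s\otimes\id\otimes\cdots\otimes\id$. For a marked object $(Y,y_s)$ of $\cD$, an \emph{intertwiner} is a map of such modules $\sM_n(X)\to\sM_n(Y)$. We write $\rho_n(X,Y)$ for the largest rank of an intertwiner.
\end{definition}

Write $\sigma_i$ for the Artin generators, and $x_s^{(i)}$ for $x_s$ acting on the $i$-th factor. The operators $x_s^{(i)}$ are conjugate under $B_n$, so intertwiners respect all of them.

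\begin{remark}\label{rem:P}
Any two projective generators are direct summands of multiples of each other. So changing $P$ and $Q$ alters $\rho_n(X,Y)$ by a factor bounded independently of $n$. It has no effect on whether $\sM_n(X)$ embeds in a direct sum of copies of $\sM_n(Y)$.

If $F\colon\cC\to\cE$ is a tensor functor and $P_\cE$ is a projective generator of $\cE$, then $\Hom_\cE(P_\cE,F(-))$ is exact and faithful. It is therefore represented by a projective generator of $\cC$, which we call \emph{adapted} to $F$ and $P_\cE$.
\end{remark}

\subsection{The algebra of intertwiners}\label{sec:inter}

Let $X\in\cC$ and $Y\in\cD$ be marked objects. Let $Z$ be the quotient of $Y^*\otimes X=X\boxtimes Y^*$ by the images of all morphisms $x_s\boxtimes\id-\id\boxtimes y_s^*$. Define
$$S:=\bigoplus_{n\geq0}S_n,\qquad S_n:=Z^{\otimes n}\Big/\sum_{i=1}^{n-1}\operatorname{im}(\id-\sigma_i),$$
where $\sigma_i$ acts through $c_{Z,Z}$. Concatenation makes $S$ an algebra in $\Ind(\cB)$. It is commutative, because $c_{Z^{\otimes a},Z^{\otimes b}}$ is a product of the $\sigma_i$. The morphism $\coev\otimes\id\colon X\to Y\otimes Y^*\otimes X$ induces a matrix $u\colon X\mto Y$ over $S$, and $u\circ x_s=y_s\circ u$ for all $s$. Put
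$$K_n:=\ker(u^{\otimes n})\subseteq X^{\otimes n}.$$
This is an object of $\cC$, as $\cC$ is closed under subobjects in $\cB$.

\begin{lemma}\label{lem:kill}
Every intertwiner $\sM_n(X)\to\sM_n(Y)$ vanishes on $\Hom_\cC(P,K_n)$.
\end{lemma}

\begin{proof}
We have $(Y^{\otimes n})^*\otimes X^{\otimes n}=X^{\otimes n}\boxtimes(Y^{\otimes n})^*=(X\boxtimes Y^*)^{\otimes n}$. Let $\pi_n$ be the projection from this object to $S_n$. Then $u^\flat=\pi_1$. By Lemma~\ref{lem:mat}(3) and induction, $(u^{\otimes n})^\flat=\pi_n\circ(\id\boxtimes\beta)$ for an automorphism $\beta$ of $(Y^{\otimes n})^*$. Hence $\pi_n$ vanishes on $K_n\boxtimes(Y^{\otimes n})^*$.

Let $E\in\cC$ represent the exact functor $\Hom_\cC(P,-)^*$. There is an isomorphism
\begin{equation}\label{eq:hom}
\Hom_\cB(V\boxtimes W^*,\,E\boxtimes Q^*)\;\cong\;\Hom_\Bbbk\big(\Hom_\cC(P,V),\,\Hom_\cD(Q,W)\big),
\end{equation}
natural in $V\in\cC$ and $W\in\cD$. Take $V=X^{\otimes n}$ and $W=Y^{\otimes n}$, and let $\xi$ correspond to $\psi\colon\sM_n(X)\to\sM_n(Y)$. Duality reverses the order of the factors, and the braiding of $\ov{\cD}$ is inverse to that of $\cD$. So $\sigma_i$ acts on $(X\boxtimes Y^*)^{\otimes n}$ as $\sigma_i\boxtimes(\sigma_{n-i}^{-1})^*$. It follows that $\xi$ factors through $\pi_n$ if and only if
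\begin{equation}\label{eq:twisted}
\psi\,\sigma_i=\sigma_{n-i}\,\psi\qquad\text{and}\qquad\psi\,x_s^{(i)}=y_s^{(n+1-i)}\,\psi\qquad\text{for all $i$ and $s$.}
\end{equation}

Now let $\varphi$ be an intertwiner, and let $\Delta\in B_n$ be the half twist. Then $\psi=\Delta\varphi$ satisfies \eqref{eq:twisted}. The corresponding $\xi$ therefore vanishes on $K_n\boxtimes(Y^{\otimes n})^*$. By naturality of \eqref{eq:hom}, $\psi$ vanishes on $\Hom_\cC(P,K_n)$, and so does $\varphi$.
\end{proof}

\begin{theorem}\label{thm:criterion}
For marked objects $X\in\cC$ and $Y\in\cD$, the following are equivalent.
\begin{enumerate}
\item There are a simple commutative algebra $A$ in $\cB$ and a monomorphism of marked objects $\Phi(X)\to\Phi(Y)$, where $\Phi\colon\cB\to\cB_A$ is the free module functor.
\item For suitable $P$ and $Q$, the module $\sM_n(X)$ embeds in $\sM_n(Y)$ for all $n$.
\item For infinitely many $n$, the module $\sM_n(X)$ embeds in a direct sum of copies of $\sM_n(Y)$.
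\item We have $\limsup_n\rho_n(X,Y)^{1/n}=\FP(X)$.
\end{enumerate}
These conditions imply that $\FP(X)\leq\FP(Y)$.
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2). Let $v\colon\Phi(X)\to\Phi(Y)$ be the monomorphism. Naturality of $e_{X,-}$ and $e_{Y,-}$ gives
$$(v\otimes\id)\,\Phi(c_{X,X})=\Phi(c_{X,Y})\,(\id\otimes v),\qquad\Phi(c_{Y,Y})\,(\id\otimes v)=(v\otimes\id)\,\Phi(c_{Y,X}).$$
As $c_{Y,X}c_{X,Y}=\id$, we get $\Phi(c_{Y,Y})\,(v\otimes v)\,\Phi(c_{X,X})=v\otimes v$. The braiding of $Y$ with itself in $\cD$ is $c_{Y,Y}^{-1}$. So the monomorphism $v^{\otimes n}$ commutes with the braid groups and the markings. Apply $\Hom(P_A,-)$ for a projective generator $P_A$ of the finite tensor category $\cB_A$. This gives (2), with $P$ and $Q$ adapted to $P_A$ and the two restrictions of $\Phi$.

Condition (2) implies (3) and (4), by \eqref{eq:FP} and Remark~\ref{rem:P}.

Suppose that (3) or (4) holds. We claim that all $K_n$ vanish. Assume that $K_t\neq0$, and write $n=qt+r$ with $q\geq1$ and $0\leq r<t$. Then $K_n$ contains each subobject $X^{\otimes a}\otimes K_t\otimes X^{\otimes b}$ with $a+t+b=n$. So $K_n\neq0$, and $X^{\otimes n}/K_n$ is a quotient of $(X^{\otimes t}/K_t)^{\otimes q}\otimes X^{\otimes r}$. By Lemma~\ref{lem:kill}, the first fact contradicts (3). By Lemma~\ref{lem:kill} and \eqref{eq:FP}, the second gives
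$$\limsup_n\rho_n(X,Y)^{1/n}\;\leq\;\FP(X^{\otimes t}/K_t)^{1/t}\;<\;\FP(X),$$
which contradicts (4). This proves the claim, and Theorem~\ref{thm:null} now yields (1).

The last statement follows from (1), since $\Phi$ preserves Frobenius--Perron dimensions.
\end{proof}

\subsection{Main application: the reconstruction theorem}\label{sec:main}

Let $A$ be a simple commutative algebra in $\cB$. Write $F\colon\cC\to\cB_A$ and $G\colon\cD\to\cB_A$ for the restrictions of the free module functor $\Phi$. Every object of $\cB$ is a quotient of some $V\boxtimes W$, so every object of $\cB_A$ is a quotient of some $F(V)\otimes G(W)$. In particular, if the image of one of $F$ and $G$ contains the image of the other, then the former functor is surjective. We first explain how braided functors arise in this situation.

\begin{proposition}\label{prop:loc}
Suppose that $G$ is surjective. Then there are a simple commutative algebra $A'$ in $\cD$ and a tensor equivalence $J\colon\cB_A\to\ov{\cD}_{A'}$ such that $JG$ is the free module functor and $JF$ is a braided tensor functor $\cC\to\cD_{A'}^{\loc}$. If $F$ is surjective as well, then all $A'$-modules are local, and $JG\colon\cD\to\cD_{A'}^{\loc}$ is braided.
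\end{proposition}

\begin{proof}
For $M\in\cB$, let $M_\cD$ be its largest subobject lying in $\cD$. Then $A':=A_\cD$ is a subalgebra of $A$, and the right adjoint of $G$ is $M\mapsto M_\cD$. Extension of scalars
$$T=-\otimes_{A'}A\colon\;\ov{\cD}_{A'}\longrightarrow\cB_A$$
is a monoidal functor. It sends $W\otimes A'$ to $G(W)$, compatibly with the half-braidings $e_{W,-}$. Its right adjoint is $J(M)=M_\cD$, which is exact and faithful because $G$ is surjective. The unit $N\to JT(N)$ is invertible for free modules $N$ by the projection formula. Both sides are right exact, so it is invertible for all $N$. Since $J$ is exact and faithful, the counit is invertible too. Thus $J$ is a monoidal equivalence. The algebra $A'$ is simple, as it corresponds to the unit object of $\cB_A$.

For $V\in\cC$, the $A'$-module $V\otimes A$ is local, because $V$ centralizes $A'$ and $A$ is commutative. So its submodule $JF(V)$ is local.

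Let $b$ be the braiding of $\ov{\cD}^{\loc}_{A'}$, transported to $\cB_A$. It is induced by $c$. Hence, for local $M$ and $M'$ and any morphism $\pi\colon G(W)\to M$, we have
\begin{equation}\label{eq:b}
b_{M,M'}\,(\pi\otimes\id)=(\id\otimes\pi)\,e_{W,M'}.
\end{equation}
Take $M=F(V)$ and $M'=F(V')$, and let $\pi$ be an epimorphism. We have
$$e_{W,F(V')}=\Phi(c_{W,V'})=\Phi(c_{V',W})^{-1}=e_{V',G(W)}^{-1}.$$
By naturality of $e_{V',-}$, the right side of \eqref{eq:b} equals $e_{V',F(V)}^{-1}\,(\pi\otimes\id)$. Therefore $b_{F(V),F(V')}=F(c_{V',V})^{-1}$. The braiding of $\cD_{A'}^{\loc}$ is the reverse of $b$, so $JF$ is braided.

If $F$ is surjective, then every $A'$-module is a quotient of a local one, and so is local. Taking $\pi=\id$ in \eqref{eq:b} gives $b_{G(W),G(W')}=G(c_{W,W'})$. Reversing both braidings shows that $JG$ is braided.
\end{proof}

\begin{theorem}\label{thm:main}
For marked tensor generators $X\in\cC$ and $Y\in\cD$, the following are equivalent.
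\begin{enumerate}
\item There are a braided finite tensor category $\cE$ and surjective braided tensor functors $F\colon\cC\to\cE$ and $G\colon\cD\to\cE$ such that $F(X)\cong G(Y)$ as marked objects.
\item For suitable $P$ and $Q$, we have $\sM_n(X)\cong\sM_n(Y)$ for all $n$.
\item For infinitely many $n$, each of $\sM_n(X)$ and $\sM_n(Y)$ embeds in a direct sum of copies of the other.
\item We have $\FP(X)=\FP(Y)=\limsup_n\rho_n(X,Y)^{1/n}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1)$\Rightarrow$(2), choose $P$ and $Q$ adapted to the same projective generator of $\cE$. Both modules are then isomorphic to $\sM_n(F(X))$. Clearly (2) implies (3). Applying Theorem~\ref{thm:criterion} in both directions shows that (3) implies (4).

Assume (4). Theorem~\ref{thm:criterion} provides $A$ and a marked monomorphism $F(X)\to G(Y)$ in $\cB_A$. It is an isomorphism, since both objects have the same Frobenius--Perron dimension. As $X$ and $Y$ are tensor generators, $F$ and $G$ have the same image. So both are surjective, and Proposition~\ref{prop:loc} gives (1) with $\cE=\cD_{A'}^{\loc}$.
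\end{proof}

\begin{corollary}\label{cor:nondeg}
If $\cC$ and $\cD$ are non-degenerate, then the conditions of Theorem~\ref{thm:main} hold if and only if there is a braided tensor equivalence $\cC\simeq\cD$ that sends $X$ to $Y$ as marked objects. Otherwise, there is $\lambda<1$ with $\rho_n(X,Y)\leq\lambda^n\max\{\dim\sM_n(X),\dim\sM_n(Y)\}$ for all large $n$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:ff}, the functors in Theorem~\ref{thm:main}(1) are equivalences. If condition (4) fails, then $\limsup_n\rho_n(X,Y)^{1/n}<\max\{\FP(X),\FP(Y)\}$, and the bound follows from \eqref{eq:FP}.
\end{proof}

Suitable markings recover more structure.

\begin{corollary}\label{cor:marked}
Let $\cC$ and $\cD$ be non-degenerate.
\begin{enumerate}
\item Suppose that $\cC$ and $\cD$ are modular, with tensor generators $X$ and $Y$ marked by their twists. If $\sM_n(X)\cong\sM_n(Y)$ for infinitely many $n$, then there is an equivalence of ribbon categories $\cC\simeq\cD$ that sends $X$ to $Y$.
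\item Let $\Psi\colon\cC\to\cD$ be a $\Bbbk$-linear equivalence. Mark $P$ and $\Psi(P)$ by the actions of $\End(P)$. If $\sM_n(P)\cong\sM_n(\Psi(P))$ for infinitely many $n$, then $\Psi$ has the structure of a braided tensor functor.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases Corollary~\ref{cor:nondeg} gives a braided equivalence $\Theta$ respecting the markings. In (1), the ratio of the two twists is a monoidal natural automorphism of $\Theta$ that is the identity at $X$. The objects at which it is the identity form a tensor subcategory, so it is the identity everywhere. In (2), we have $\Theta(P)\cong\Psi(P)$ compatibly with $\End(P)$. Both functors are exact, so $\Theta\cong\Psi$.
\end{proof}

Borrowing a term from the symmetric setting \cite{CEO}, call a braided finite tensor category \emph{incompressible} if every surjective braided tensor functor out of it is an equivalence. A \emph{quotient} of the pair $(\cC,X)$ is a pair $(\cE,F(X))$, with $F\colon\cC\to\cE$ surjective and braided.

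\begin{corollary}\label{cor:incomp}
Each pair $(\cC,X)$, with $X$ a tensor generator, has an incompressible quotient, unique up to equivalence. Two pairs satisfy the conditions of Theorem~\ref{thm:main} if and only if their incompressible quotients are equivalent.
\end{corollary}

\begin{proof}
If a surjective functor $F$ is not an equivalence, then $F^R(\one)$ has length at least $2$ by Lemma~\ref{lem:ff}(1). So $F$ divides the Frobenius--Perron dimension of the category by at least $2$, which proves existence. Condition (3) of Theorem~\ref{thm:main}, taken for all $n$, is an equivalence relation, and it holds between a pair and its quotients. For two incompressible pairs, condition (1) says that they are equivalent. The remaining statements follow.
\end{proof}

\subsection{Detecting categories of local modules}\label{sec:local}

In this part $\Sigma=\varnothing$.

\begin{theorem}\label{thm:local}
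Let $\cC$ be non-degenerate with tensor generator $X$. The following are equivalent.
\begin{enumerate}
\item There is a simple commutative algebra $A'$ in $\cD$ such that $\cC$ is equivalent to a braided tensor subcategory of $\cD_{A'}^{\loc}$.
\item There is $Y\in\cD$ such that, for suitable $P$ and $Q$, the module $\sM_n(X)$ is a quotient of $\sM_n(Y)$ for all $n$.
\item There is $Y\in\cD$ such that, for infinitely many $n$, the module $\sM_n(X)$ is a quotient of a direct sum of copies of $\sM_n(Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1), and let $Y\in\cD$ be the object underlying the local module $X$. The canonical epimorphism $Y^{\otimes n}\to X\otimes_{A'}\cdots\otimes_{A'}X$ is $B_n$-equivariant. The functor $\Hom_\cD(Q,-)$ is exact and faithful on $\cC$, so it is represented by a projective generator $P$ of $\cC$. This gives (2), and (2) clearly implies (3).

Assume (3). With $E$ as in the proof of Lemma~\ref{lem:kill}, we have
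$$\sM_n(X)^*\cong\Hom_\cC(X^{\otimes n},E)\cong\Hom_\cC(E^*,(X^*)^{\otimes n}).$$
Here $E^*$ is a projective generator, and the transpose of $\sigma_i$ corresponds to $\sigma_{n-i}$. The same holds for $Y$. So, for infinitely many $n$, the module $\sM_n(X^*)$ embeds in a direct sum of copies of $\sM_n(Y^*)$.

By Theorem~\ref{thm:criterion}, there is a simple commutative algebra $A$ with $F(X^*)\subseteq G(Y^*)$ in $\cB_A$. Since $X^*$ is a tensor generator, the image of $G$ contains that of $F$, and so $G$ is surjective. Proposition~\ref{prop:loc} gives a braided tensor functor $\cC\to\cD_{A'}^{\loc}$. It is an equivalence onto its image by Lemma~\ref{lem:ff}.
\end{proof}

\begin{remark}
If $\cD_{A'}^{\loc}$ is modular, then the subcategory in (1) is a Deligne tensor factor of it, by the decomposition theorem of Laugwitz--Walton \cite[Theorem~4.17]{LW1}.
\end{remark}

\section{Applications and examples}\label{sec:examples}

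We first specialize to Hopf algebras [Section~\ref{sec:Hopf}]. We then discuss relative monoidal centers and the limits of our results [Section~\ref{sec:ex}]. Here $\Sigma=\varnothing$, and all Hopf algebras and modules are finite-dimensional.

\subsection{Factorizable Hopf algebras and Drinfeld doubles}\label{sec:Hopf}

A quasi-triangular Hopf algebra $H$ is \emph{factorizable} if its Drinfeld map $H^*\to H$ is bijective. This is equivalent to non-degeneracy of $\lmod{H}$ \cite{Shi2}. We call two quasi-triangular Hopf algebras \emph{twist equivalent} if one is isomorphic, together with its R-matrix, to a Drinfeld twist of the other.

Each module $M$ carries a Yang--Baxter operator, and so $B_n$ acts on $M^{\otimes n}$. Comparing Yang--Baxter operators through all of these representations is the point of view of \cite{LPW}, where the unitary involutive case is classified.

\begin{corollary}\label{cor:Hopf}
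Let $H$ and $H'$ be factorizable Hopf algebras.
\begin{enumerate}
\item Let $M$ and $M'$ be tensor generators of $\lmod{H}$ and $\lmod{H'}$. Then $M^{\otimes n}\cong M'^{\otimes n}$ as $B_n$-modules for all $n$ if and only if some braided tensor equivalence $\lmod{H}\simeq\lmod{H'}$ sends $M$ to $M'$.
\item The Hopf algebras $H$ and $H'$ are twist equivalent if and only if $H^{\otimes n}\cong H'^{\otimes n}$ as $B_n$-modules for all $n$.
\item For each $N$ there is an integer $n(N)$, independent of $\Bbbk$, such that in dimension $N$ it suffices to check \textnormal{(2)} for $n=n(N)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $P=H$ we have $\sM_n(M)=M^{\otimes n}$. A tensor equivalence preserves dimensions, as these are Frobenius--Perron dimensions. So it sends the regular module $H=\bigoplus_LP(L)^{\oplus\dim L}$ to $H'$, where $P(L)$ is the projective cover of the simple module $L$. Now (1) follows from Corollary~\ref{cor:nondeg}.

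It also follows that a tensor equivalence commutes with the forgetful functors, viewed as linear functors. Its monoidal structure is therefore given by a twist \cite[Section~5.14]{EGNO}. So braided equivalence of the module categories is the same as twist equivalence, and (2) is the case $M=H$, $M'=H'$ of (1).

For (3), note that the restriction of $H^{\otimes n}$ to $B_t$, for $t\leq n$, is a sum of $N^{n-t}$ copies of $H^{\otimes t}$. By the Krull--Schmidt theorem, an isomorphism for $n$ strands gives one for each $t\leq n$. Suppose that no $n$ works. Choose, for each $n$, a counterexample $(H_n,H_n')$ over an algebraically closed field $\Bbbk_n$. Let $(H,H')$ be their ultraproduct along a non-principal ultrafilter. This is a pair of $N$-dimensional factorizable Hopf algebras over an algebraically closed field.

For fixed $t$, the existence of an isomorphism of $B_t$-modules is a first-order condition on the structure constants. So is twist equivalence. By \L o\'s's theorem, $H^{\otimes t}\cong H'^{\otimes t}$ for all $t$, while $H$ and $H'$ are not twist equivalent. This contradicts (2).
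\end{proof}

Two finite tensor categories are Morita equivalent if and only if their centers are equivalent as braided tensor categories \cite[Theorem~8.12.3]{EGNO}. The center of $\lmod{H}$ is $\lmod{\Drin(H)}$, and $\Drin(H)$ is factorizable of dimension $(\dim H)^2$. So we obtain the following.

\begin{corollary}\label{cor:Morita}
For Hopf algebras $H$ and $H'$ of dimension $N$, the following are equivalent.
\begin{enumerate}
\item The tensor categories $\lmod{H}$ and $\lmod{H'}$ are Morita equivalent.
\item We have $\Drin(H)^{\otimes n}\cong\Drin(H')^{\otimes n}$ as $B_n$-modules for all $n$.
\item Such an isomorphism exists for $n=n(N^2)$. \qed
\end{enumerate}
\end{corollary}

\subsection{Examples}\label{sec:ex}

\begin{example}[Relative monoidal centers]
Let $K$ be a factorizable Hopf algebra and $H$ a Hopf algebra in $\lmod{K}$. The corresponding relative monoidal center consists of the Yetter--Drinfeld modules over $H$, or equivalently of the modules over the braided Drinfeld double $\Drin_K(H,H^*)$ \cite[Examples~4.12 and~4.13]{LW1}. It is non-degenerate by \cite[Theorem~6.2]{Shi2}. So Corollary~\ref{cor:Hopf} decides when two of these categories are equivalent, using only the explicit R-matrices of the doubles.
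\end{example}

\begin{example}[The small quantum group $u_q(\mathfrak{sl}_2)$]
Let $\Bbbk$ have characteristic zero, and let $q$ have odd order at least $3$. Then $\lmod{u_q(\mathfrak{sl}_2)}$ is modular; see \cite[Example~5.3]{LW1}. Every simple module, including the projective Steinberg module, is a composition factor of a tensor power of the two-dimensional simple module $V$. Hence $V$ is a tensor generator. So the $4\times4$ Yang--Baxter operator of $V$ characterizes this category: any non-degenerate braided finite tensor category with a tensor generator affording the representations $V^{\otimes n}$ is equivalent to $\lmod{u_q(\mathfrak{sl}_2)}$.
\end{example}

\begin{example}[Non-degeneracy is needed in Corollary~\ref{cor:nondeg}]
A faithful $d$-dimensional representation of any finite group gives the permutation action on $(\Bbbk^d)^{\otimes n}$. In all of these cases, the incompressible quotient of Corollary~\ref{cor:incomp} is the category of vector spaces, with the object $\Bbbk^d$.
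\end{example}

\begin{example}[Composition factors do not suffice]\label{ex:char}
Let $\Bbbk$ have characteristic $p$. Take $H=\Bbbk[x]/(x^{p^2})$ and $H'=\Bbbk[x,y]/(x^p,y^p)$, with primitive generators. Their Drinfeld doubles are the local commutative algebras $H^*\otimes H$ and $H'^*\otimes H'$, both of dimension $p^4$. These need three and four generators, respectively, so their module categories are inequivalent.

Filter each regular module with trivial factors. This gives a $B_n$-stable filtration of its $n$-th tensor power, whose associated graded module is the permutation module $(\Bbbk^{p^4})^{\otimes n}$. So the two sequences of representations have the same composition factors. By Corollary~\ref{cor:Morita} they are not isomorphic, and only the extensions distinguish them.
\end{example}

For complex braided fusion categories the modules $\sM_n(X)$ are semisimple by a theorem of Godfard \cite{God}, so the phenomenon of Example~\ref{ex:char} cannot occur there. Our methods leave two points open.

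\begin{question}
In characteristic zero, is a non-semisimple modular category determined by the composition factors of the modules $\sM_n(X)$? Can the integer $n(N)$ of Corollary~\ref{cor:Hopf} be bounded explicitly?
\end{question}

\end{document}
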